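\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbf E}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A power saving for non-flat algebraic curves]{A power saving for incidences with non-flat algebraic curves, and the Elekes--R\'onyai problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the Szemer\'edi--Trotter bound $O(n^{4/3})$ by a power of $n$ for every two-parameter algebraic family of plane curves which is not locally equivalent to the family of lines. As a consequence, a real polynomial takes $\gg n^{3/2+c}$ values on every $n\times n$ grid unless, up to composition, it is affine in one of its variables. The proof uses heights of algebraic numbers and applies to curves of any genus.
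\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A polynomial $f\in\R[x,y]$ is \emph{special} if it can be written as $h(u(x)+v(y))$ or $h(u(x)v(y))$. By a theorem of Elekes and R\'onyai \cite{ER00}, any other polynomial takes superlinearly many values on $n\times n$ grids. Raz--Sharir--Solymosi \cite{RSS16} obtained $\gg n^{4/3}$ values, and the record is $\gg n^{3/2}$, due to Solymosi--Zahl \cite{SZ24}. The conjectured bound $n^{2-\epsilon}$ was recently disproved by Pohoata \cite{Poh26} and by Liu \cite{Liu26}, whose example is $(x-y)^2+Mx$. This leaves open whether $3/2$ might be the true exponent.

The exponent $3/2$ comes from applying the Szemer\'edi--Trotter bound to the curves $f(x_1,y_1)=f(x_2,y_2)$. That bound is attained by lines, and hence by families which become lines after a real change of coordinates; see \cite{SS23}. For unit circles it was improved by a power by OpenAI \cite{OAI26}; see Solymosi \cite{Sol26} for an explicit version. We show that lines are the only obstruction to such an improvement.

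Let $F(p,q)$ be an irreducible polynomial on $\C^2\times\C^2$. We call $F$ \emph{nondegenerate} if
\begin{equation}\label{eq:MA}
\det\begin{pmatrix}0&F_q\\ F_p&F_{pq}\end{pmatrix}
\end{equation}
does not vanish identically on $\{F=0\}$. This says that the curves $F(\cdot,q)=0$ through a general point have varying tangents there. We call $F$ \emph{flat} if, near some point of $\{F=0\}$, holomorphic changes of the coordinates $p$ and $q$ separately turn $F=0$ into $p_2=q_1p_1+q_2$.

\begin{thm}\label{thm:main}
Let $F$ be nondegenerate and not flat, and let $t\geq2$. There is $c>0$ with the following property. If $P,Q\subset\R^2$ have at most $n$ elements each, and the graph
\[
E=\{(p,q)\in P\times Q\mid F(p,q)=0\}
\]
contains no $K_{t,t}$, then $|E|\ll_{F,t} n^{4/3-c}$.
\end{thm}

Say that $f$ is of \emph{affine type} if $f(x,y)$ or $f(y,x)$ equals
\begin{equation}\label{eq:affine}
h\bigl(a(y)\,(b(y)u(x)+v(y))^e\bigr)
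\end{equation}
for some complex polynomials $h,a,b,u,v$ and some $e\geq1$. This includes the special polynomials.

\begin{thm}\label{thm:ER}
If $f\in\R[x,y]$ is not of affine type, then there is $c>0$ such that
\[
|f(A,B)|\gg_f n^{3/2+c}
\]
for all $A,B\subset\R$ with $|A|=|B|=n$.
\end{thm}

In particular, the expansion exponent of the polynomials in \cite{Poh26,Liu26} lies strictly between $3/2$ and $2$. A second consequence extends the unit distance theorem of \cite{OAI26}.

\begin{cor}\label{cor:norms}
Let $\Gamma$ be an irreducible algebraic curve which is neither a line nor a parabola. There is $c>0$ such that any $n$ points of $\R^2$ form $O(n^{4/3-c})$ pairs with difference on $\Gamma$. The same bound therefore holds for unit distances in any norm whose unit circle is semialgebraic and contains no segment and no parabolic arc.
\end{cor}

Here is an outline of the proof. A nearly extremal configuration contains a cell in which a large share of all pairs of curves meet at configuration points. We move the cell to $\Qbar$ and choose coordinates of least height $H$. An interpolation determinant shows that the curves through one point behave like points of small height on their pencil. Siegel's lemma passes this property to intersections of curves from different pencils, and these intersections then equidistribute at all places. Reciprocity on a curve turns the equidistribution into coordinates of height $o(H)$ for most of each pencil. A non-flat family has few symmetries, so these coordinates can be glued, contradicting the choice of $H$.

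The general strategy of combining a dense cell, specialization, heights, an ultraproduct and derivations is that of \cite{OAI26}. The cell structure of extremal configurations was studied by Katz--Silier \cite{KS23}. The arithmetic in \cite{OAI26,Sol26} rests on the factorization $z\bar z=1$ of the circle, and Sections~\ref{sec:heights} and~\ref{sec:charts} replace it. Lemma~\ref{lem:gcd} is in the spirit of Bombieri--Pila \cite{BP89}, and Lemma~\ref{lem:equi} is an elementary form of the equidistribution of small points \cite{SUZ97}. The reduction of Theorem~\ref{thm:ER} to incidences is the proximity argument of \cite{SZ24}.

\begin{rem}
The proof is by contradiction and gives no value of $c$. Theorem~\ref{thm:ER} does not cover the nonspecial polynomials of affine type, such as $x(x+y)$. Their curves are lines in suitable coordinates, and for them we do not improve on \cite{SZ24}.
\end{rem}

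\section{The polynomial is non-flat}\label{sec:non-flat}

In this section, we deduce Theorem~\ref{thm:ER} and Corollary~\ref{cor:norms} from Theorem~\ref{thm:main}. We use the fact that, in arbitrary coordinates, lines satisfy a second order equation whose right side is a cubic polynomial in the slope.

\begin{lem}\label{lem:non-flat}
Let $f$ not be of affine type, and put $p=(x_1,x_2)$ and $q=(y_1,y_2)$. Then every irreducible factor $F$ of $f(x_1,y_1)-f(x_2,y_2)$ is nondegenerate and not flat.
\end{lem}

\begin{proof}
Since $f$ is not special, $f_x/f_y$ is not a function of $x$ times a function of $y$ \cite{ER00,Tao15}. Put $\rho=f_{xy}/(f_xf_y)$. Up to factors which do not vanish identically on $\{F=0\}$, the determinant \eqref{eq:MA} is $\rho(x_1,y_1)-\rho(x_2,y_2)$. If it vanished there, $\rho$ would be constant on a component of the general level curve of $f$. Then
\[
\partial_x\partial_y\log(f_x/f_y)=\rho_xf_y-\rho_yf_x=0,
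\]
a contradiction.

Suppose that $F$ is flat. The function $f_y/f_x$ has a zero or a pole along an irreducible curve $W$ which is neither horizontal nor vertical. After exchanging $x$ and $y$, it has a zero, so $f_y=0$ on $W$. Moreover $f$ is nonconstant on $W$, since otherwise $f_y/f_x=w_y/w_x\neq0$ there, where $w$ is an equation of $W$.

By L\"uroth's theorem, the coefficients of $f(x,\cdot)$ generate a field $\C(u(x))$ with $u$ a polynomial. Taking $u$ as a new variable preserves flatness. We may thus assume that distinct general $x$ give distinct polynomials $f(x,\cdot)$.

Choose $y_1,y_2$ algebraically independent over the coefficients, and a component $\gamma$ of $F(\cdot,q)=0$. By analytic continuation, the curves $F(p,\cdot)=0$ with $p\in\gamma$ satisfy near $q$ one and the same second order equation, cubic in the slope and with holomorphic coefficients. Choose $x_1$ with $(x_1,y_1)\in W$, and let $(x_1,x_2)\in\gamma$. The value $f(x_2,y_2)=f(x_1,y_1)$ is transcendental over $y_2$. So $(x_2,y_2)$ is a generic point of the plane, and $f_xf_y\neq0$ there. The equation
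\[
f(x_2,\phi(y))=f(x_1,y),\qquad \phi(y_1)=y_2,
\]
defines a nonconstant germ $\phi$ with $\phi'(y_1)=0$. By uniqueness of solutions, $\phi$ does not depend on $x_2$. Hence neither does $f(x_2,\cdot)$, and $x_2$ is unique.

The projection of $\gamma$ to the first axis is finite and unramified over $x_1$, so it has degree one. Comparing degrees gives $f(x,y_1)=f(\alpha x+\beta,y_2)$ identically in $x$. Now fix $y_2$ and let $y_1$ vary. We obtain
\[
f(x,y)=g\bigl(\alpha(y)(x+r(y))\bigr)
\]
with algebraic functions $\alpha,r$ and a polynomial $g=\sum g_jz^j$, whose second highest coefficient we may take to be zero. Then $r$ and all $g_j\alpha^j$ are rational functions. Let $e=\gcd\{j\mid g_j\neq0\}$. We get $f=h(\alpha^e(x+r)^e)$ with $\alpha^e$ rational. The argument of $h$ is integral over $\C[x,y]$, so it is a polynomial. By Gauss's lemma, $f$ has the form \eqref{eq:affine}, a contradiction.
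\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ER}]
Let $F$ be as in Lemma~\ref{lem:non-flat}. If a product of two irreducible curves lies in $\{F=0\}$, then \eqref{eq:MA} vanishes on it, so there are finitely many such products. Let $\Gamma$ be the union of their first factors, over all $F$. By B\'ezout's theorem, the incidences with $p\notin\Gamma$ contain no $K_{t,t}$ for some $t=t(f)$.

Delete the $O(1)$ elements $a\in A$ for which $f(a,\cdot)$ is constant or $\{a\}\times\C\subset\Gamma$. Put $M=|f(A,B)|\gg n$ and $r=\lfloor n^2/(CM)\rfloor$, with $C$ large. We may assume $r\geq1$. Cut $A$ and $B$ into $r$ intervals of $O(n/r)$ elements. A level curve of $f$ meets $O(r)$ of the resulting boxes. By Cauchy--Schwarz, there are $\gg n^4/(Mr)\geq Cn^2$ pairs $(a_1,b_1),(a_2,b_2)$ in a common box and on a common level curve. Only $O(n^2)$ of them have $(a_1,a_2)\in\Gamma$. The others are incidences between $O(n^2/r)=O(M)$ points $(a_1,a_2)$ and $O(M)$ curves $(b_1,b_2)$. Theorem~\ref{thm:main} gives $n^2\ll M^{4/3-c}$.
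\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norms}]
The relation $p-q\in\Gamma$ is nondegenerate, and two translates of $\Gamma$ have $O(1)$ common points. If the relation is flat, the slope $m=dy/dx$ of $\Gamma$ satisfies $dm/dx=g(m)$, where $g$ has degree $3$ after a general linear change of coordinates. The forms $dm/g(m)$ and $m\,dm/g(m)$ have algebraic primitives, so they have no residues. Hence $g$ has a triple root $m_0$. Then $x$ and $y$ are polynomials of degree at most $2$ in $1/(m-m_0)$, and $\Gamma$ is a parabola.
\end{proof}

\section{Dense incidence graphs}\label{sec:graphs}

From now on we assume that Theorem~\ref{thm:main} fails for $F$. An ultraproduct of counterexamples is a graph with $|P|,|Q|\leq n$ and $|E|\geq n^{4/3-o(1)}$, where $n$ is infinite.

We use the usual nonstandard conventions. Graphs, sets of vertices and distributions are internal, $O(1)$ means finite, and $o(1)$ means infinitesimal. Probabilities refer to Loeb measure. Varieties are ordinary varieties of finite degree, and $\epsilon,m,s$ are standard. A random point of an irreducible variety is \emph{diffuse} if it lies in any given proper closed subset with probability zero. It is then almost surely generic over any given countable field.

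Let $\K$ be the ultrapower of $\Qbar$. For the $i$th counterexample, the Nullstellensatz gives a homomorphism to $\Qbar$ from the ring generated by the coordinates and the coefficients of $F$. We choose it to kill no nonzero value of an integer polynomial whose degree and coefficients are bounded by $i$. The vertices thus become distinct points of $\K^2$ with the same incidences, and the algebraic closure $k$ of the coefficient field embeds in $\K$. The word \emph{generic} refers to $k$ unless we say otherwise. Any countable subfield of $\K$ containing $k$ embeds in $\C$ over $k$.

The real coordinates are used only in Lemma~\ref{lem:partition} and through the bound
\begin{equation}\label{eq:ST}
e(P',Q')\ll(|P'||Q'|)^{2/3}+|P'|+|Q'|
\end{equation}
of \cite[Theorem 1.1]{FPSSZ17} for the number of edges between $P'\subset P$ and $Q'\subset Q$. In any subgraph, the vertices on a given curve carry $O(|P|+|Q|)$ edges. By overspill, we may therefore assume that all vertices are generic.

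For a divisor $Z\subset X\times Y$, write $\gamma_q\subset X$ and $Z_p\subset Y$ for its fibres. We call $Z_p$ the \emph{pencil} at $p$.

\begin{lem}\label{lem:model}
There are smooth projective surfaces $X,Y$ and an irreducible divisor $Z\subset X\times Y$ over $k$, related to $\{F=0\}$ by generically finite correspondences in each factor, with the following properties.
\begin{enumerate}
\item[(a)] The fibres $\gamma_q$ over generic points are irreducible and distinct, and they have no base points. The same holds for the $Z_p$.
\item[(b)] Let $x,p_1,p_2,p_3\in X$ be independent generic points. The triples $(q_1,q_2,q_3)$ with $q_i\in Z_x\cap Z_{p_i}$ are all conjugate over $\overline{k(p_1,p_2,p_3)}(x)$.
\item[(c)] Let $p,p'$ be generic, and equal or independent. If $(a,b)$ is a generic point of $Z_p\times Z_{p'}$, then $\gamma_a$ and $\gamma_b$ meet transversally in $\nu=\gamma_a\cdot\gamma_b$ points. Those other than $p$ are generic over $k(p,p')$; we call them the \emph{moving} points.
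\end{enumerate}
\end{lem}

\begin{proof}
Let $(x_0,y_0)$ be a generic point of $\{F=0\}$, and put $\mathcal A=\overline{k(x_0)}$ and $\mathcal B=\overline{k(y_0)}$. Let $\mathcal A'$ be an independent conjugate of $\mathcal A$ over $\mathcal B$. Let $k(y_1)$ be the field of definition of the locus of $x_0$ over $\mathcal B$. By nondegeneracy, the tangent to this curve at $x_0$ is transcendental over $\mathcal A$. Hence $\mathcal A$ and $\mathcal A'$ are independent over $k$, and $k(y_1)$ has transcendence degree $2$.

Put $k(x)=\mathcal A\cap\mathcal A'(x_0,y_1)$, a finite extension of $k(x_0)$. Let $k(y)\supset k(y_1)$ be the field of definition of the locus of $x$ over $\mathcal B$. This locus is the only component through $x$ of the preimage of the previous one, so $k(y)\subset k(x,y_1)$. Thus $\mathcal A'(x,y)=\mathcal A'(x_0,y_1)$ is regular over $k(x)$. By symmetry, $k(x,x',y)$ is regular over $k(x')$, where $x'$ is the conjugate of $x$ in $\mathcal A'$. So $y$ has the same degree over $k(x,x')$, over $\mathcal A'(x)$ and over $\mathcal A\mathcal A'$. In other words,
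\begin{equation}\label{eq:conj}
\text{the generic curves through $x$ and $x'$ are conjugate over }\mathcal A\mathcal A'.
\end{equation}
Regularity also shows that the locus of $y$ over $\mathcal A$ is defined over $k(x)$. Replace $k(x)$ by the field of definition of this locus. This only identifies points with the same pencil, and it preserves \eqref{eq:conj}. Take smooth projective models of $k(x)$ and $k(y)$, and blow up the base points. This gives (a).

Since there are no base points, a dimension count shows that every curve through two independent generic points is generic, and dually. Specializing $p_2,p_3$ to $k$-points shows that
\[
\overline{k(x,p_1)}\cap\Bigl(\overline{k(x,p_2,p_3)}\;\overline{k(p_1,p_2,p_3)}\Bigr)=\overline{k(x)}\;\overline{k(p_1)}.
\]
By \eqref{eq:conj}, we can therefore move $q_1$ arbitrarily while fixing $x$, $q_2$, $q_3$ and $\overline{k(p_1,p_2,p_3)}$. This gives (b).

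In (c), $a$ and $b$ are independent generic points. So every intersection point $x$ is generic, and the intersection is transversal by nondegeneracy. If $x\neq p$, then also $x\neq p'$, and by (a) the pair $(a,b)$ is algebraic over $k(p,p',x)$. Hence $x$ is generic over $k(p,p')$.
\end{proof}

Choose at random one image in $X$ or $Y$ for each vertex, and then one vertex for each image. A positive fraction of the edges survives. So we may assume $P\subset X(\K)$, $Q\subset Y(\K)$ and $E\subset Z$. Any two vertices now have $O(1)$ common neighbours.

Let $L$ be infinite. A subgraph has \emph{type $(N,D,L)$} if one side, the \emph{short side}, has at most $LN$ vertices, the other side has at most $LN^2/D^3$ vertices, and there are at least $N^2/(LD^2)$ edges. Our graph has type $(n,n^{1/3},n^{o(1)})$.

\begin{lem}\label{lem:partition}
Let a graph have type $(N,D,L)$, and suppose $L^3\leq D$ and $L^3\leq D'\leq N/D^2$. Then it has a subgraph of type $(DD'^2,D',L^9)$ in which the roles of the two sides are exchanged.
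\end{lem}

\begin{proof}
Let $Q$ be the short side, and put $r=N/(D^2D')$ and $N'=DD'^2$. Polynomial partitioning \cite{GK15} gives a real curve of degree $O(r)$ whose complement has $O(r^2)$ cells, each with at most $|P|/r^2\leq LN'$ points. All but $O(r)$ vertices of $Q$ have $O(r)$ neighbours on this curve. By \eqref{eq:ST}, the points on it carry $O(r|Q|+|P|)=o(|E|)$ edges.

Each $q$ has neighbours in $O(r)$ cells. So some cell $P'$, with set of neighbours $Q'$, satisfies
\[
e(P',Q')\gg\frac{|E|}{r^2}\geq\frac{N'^2}{LD'^2},\qquad \frac{e(P',Q')}{|Q'|}\gg\frac{|E|}{r|Q|}\geq\frac{D'}{L^2}.
\]
Both average degrees are infinite, so the first term dominates in \eqref{eq:ST}. This gives $|Q'|\ll L^8N'^2/D'^3$.
\end{proof}

\begin{lem}\label{lem:spread}
There is a standard $\kappa>0$ with the following property. A graph of type $(N,D,L)$ with $L^3\leq D\leq N^\kappa$ has a subgraph with at least half of the edges whose short side is \emph{spread}, meaning that no curve contains more than $N^{1-\kappa}$ of its vertices.
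\end{lem}

\begin{proof}
By symmetry, let $P$ be the short side. Put $m=3\nu+6$ and take $\kappa\leq1/(100m)$. Fix a standard $d$. As long as an irreducible curve of degree at most $d$ contains more than $N^{1-\kappa}$ remaining points, remove them. This uses at most $N^{2\kappa}$ curves. By overspill, it suffices to show that the removed points carry at most half of the edges.

Suppose not. By \eqref{eq:ST} and B\'ezout's theorem, at least $N^{2-6\kappa}$ vertices $q$ have neighbours which were removed with $m$ different curves. So there are curves $\Gamma_1,\dots,\Gamma_m$ and an irreducible component $W$ of
\[
\{(q,x_1,\dots,x_m)\mid x_i\in\gamma_q\cap\Gamma_i\}
\]
which contains tuples of distinct vertices for at least $N^{1.9}$ different $q$. Any two of the $x_i$ determine these $q$ up to $O(1)$ choices. Hence $W$ dominates each $\Gamma_i\times\Gamma_j$, and it is a surface generically finite over $Y$.

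Apply the Elekes--Szab\'o theorem with exponent $11/6$ \cite[Theorem 1.1]{RSdZ16} to the image of $W$ in $\Gamma_i\times\Gamma_j\times\Gamma_l$. It shows that this image is locally of the form $\phi_i(x_i)+\phi_j(x_j)+\phi_l(x_l)=0$. So the $m$ foliations $x_i=\mathrm{const}$ form a hexagonal web. This is an algebraic condition, and we may pass to $\C$. By Bol's theorem \cite[Chapter 1]{PP15}, a hexagonal $m$-web with $m\neq5$ is locally equivalent to $m$ pencils of lines.

We thus have local coordinates on $Y$ in which, for every $q$, there are $m$ points $x\in\gamma_q$ such that $Z_x$ contains a line through $q$. Let $\Phi$ be a local equation of $Z$, and let subscripts denote derivatives in these coordinates. The curvature expression
\[
\Phi_{11}\Phi_2^2-2\Phi_{12}\Phi_1\Phi_2+\Phi_{22}\Phi_1^2
\]
is a section of a line bundle of degree $3\nu$ on the irreducible curve $\gamma_q$. It has $m$ zeros, so it vanishes. Hence all pencils are locally lines and $F$ is flat, a contradiction.
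\end{proof}

Call a graph of type $(N,D,L)$ \emph{regular} if all degrees are $\gg N/(LD)^2$ on the short side and $\gg D/L^2$ on the other side. Repeatedly deleting vertices of small degree gives a regular subgraph with half of the edges.

\begin{lem}\label{lem:walk}
Consider a regular graph of type $(N,D,L)$ with spread short side $Q$, where $D=N^{o(1)}$ and $L\leq D^{1/100}$.
\begin{enumerate}
\item[(a)] Let $Q'\subset Q$ have $\alpha N$ elements. Let $P'$ be the set of vertices with at least $j$ neighbours in $Q'$, and $Q''$ the set of vertices with at least $j$ neighbours in $P'$. If $j=1$ and $\alpha\geq D^{-3/2}$, or $j=2$ and $\alpha\geq D^{-1/2}$, then
\[
e(P',Q')\gg\alpha N^2/(LD)^2,\qquad |Q''|\geq\alpha^{1/4}L^{-5}N.
\]
For $j=2$, this remains true after deleting any $O(|P|)$ edges.
\item[(b)] Choose $q\in Q$ with probability proportional to its degree, and then $m$ independent random walks $q,p_i,q_i$. The tuple $(q,q_1,\dots,q_m)$ is diffuse in $Y^{m+1}$. In any internal set of such tuples, almost every tuple shares $(q_1,\dots,q_m)$ with more than $N^{1-\kappa}$ others.
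\end{enumerate}
\end{lem}

\begin{proof}
(a) The first bound follows from regularity, since $|P|$ is negligible in comparison when $j=2$. Write $|P'|=\beta N^2/D^3$. Then \eqref{eq:ST} gives $\alpha L^{-2}\ll(\alpha\beta)^{2/3}+\beta/D$, so $\beta\gg\alpha^{1/2}L^{-3}$. In the same way $e(P',Q'')\gg\beta N^2/(LD)^2$, and $|Q''|\gg\beta^{1/2}L^{-3}N$.

(b) Almost surely all $q_i\neq q$. Two vertices have $O(1)$ common neighbours, so each such tuple has probability at most $N^{-m-1+o(1)}$. Both claims follow, since $|Q|\leq N^{1+o(1)}$ and $Q$ is spread.
\end{proof}

\section{The height estimates}\label{sec:heights}

This section contains three consequences of the product formula.

Let $h$ be the absolute logarithmic height, and let $\int$ denote integration over the places of $\Qbar$, so that $h(a)=\int\log^+|a|$ and $\int\log|a|=0$. For $H\geq1$, the set
\[
K_H=\{a\in\K\mid h(a)=O(H)\}
\]
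is an algebraically closed field. A \emph{model} over $K_H$ is a triple as in Lemma~\ref{lem:model}, defined over $K_H$ and identified with $(X,Y,Z)$ by birational maps over $\K$ in each factor. A subgraph is \emph{rational} in the model if these maps are local isomorphisms at its vertices and send them to $K_H$-points.

In this section and the next, $H$ is infinite. We fix a model, again written $(X,Y,Z)$, and enlarge $k$ to a countable field over which all of this is defined. All points are $K_H$-points. Heights are uniformly $O(H)$ on internal sets of such points.

For a function $g$ on places, let $\|g\|$ be the standard part of $H^{-1}\int|g|$. Call $g$ \emph{integrable} if $\|g\|<\infty$. We ignore functions of norm zero, so finite sums obey the ultrametric inequality. For points of projective space put
\[
\lambda(x,y)=-\log\frac{|x\wedge y|}{|x||y|}\geq0.
\]
Let $\lambda_Z\geq0$ be a Weil function of $Z$. The usual rules for Weil functions \cite[Chapter 10]{Lan83} hold up to integrable functions which do not depend on the variable point.

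Let $q$ be a random point, and let $\phi(q)\geq0$ be a function on places whose norm is almost surely bounded. We call $\phi$ \emph{tame} if for each $\epsilon>0$ there is an integrable $g$ with $\E\|(\phi(q)-g)^+\|\leq\epsilon$. For independent samples $q_0,q_1,\dots$, tameness is equivalent to each of
\begin{equation}\label{eq:tame}
\frac1m\,\E\Bigl\|\max_{1\leq i\leq m}\phi(q_i)\Bigr\|\to0,\qquad
\E\Bigl\|\bigl(\phi(q_0)-\max_{1\leq i\leq m}\phi(q_i)\bigr)^+\Bigr\|\to0\qquad(m\to\infty).
\end{equation}
Indeed, tameness implies the first limit. The second sequence is nonincreasing and consists of the increments of $\E\|\max_i\phi(q_i)\|$, so the first limit implies the second. The second implies tameness with $g=\max_i\phi(q_i)$. A point $y$ is \emph{tame for} $q$, or for its law, if $\lambda(y,q)$ is tame.

\begin{lem}\label{lem:gcd}
Consider a rational graph of type $(N,D,L)$ with spread short side $Q$ and $L^3\leq D=N^{o(1)}$. It has a subgraph with half of the edges and the following property. For every $q\in Q$ and $\epsilon>0$, there is an integrable $g$ such that
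\[
\|(\lambda(q,q')-g)^+\|\leq\epsilon
\]
for all $q'\neq q$ which share a neighbour with $q$.
\end{lem}

\begin{proof}
By saturation, it suffices to treat one $\epsilon$ at the cost of $o(|E|)$ edges. Take $m$ large and put $\rho=\kappa/(2m+2)$. Given $q$ and other vertices $q_1,\dots,q_j$, call $q'\neq q$ \emph{new} if
\[
\int\bigl(\lambda(q,q')-\max_{i\leq j}\lambda(q,q_i)\bigr)^+>\epsilon H.
\]
Call $q$ \emph{bad} if every list with $j<m$ leaves at least $N^{1-\rho}$ new vertices.

Suppose that there are $N^{1-\rho}$ bad vertices. Choose $d\ll\sqrt m$ such that the forms of degree $d$ span a space of dimension at least $2m$ on $Y$. For each bad $q$, choose $q_1,\dots,q_m$ successively, each one new and each imposing an independent condition on these forms. The second requirement excludes only a curve, so there are at least $(N^{1-\rho}/2)^m$ choices. Some list therefore serves more than $N^{1-\kappa}$ vertices $q$. These are Zariski dense. So we can choose $y_1,\dots,y_m$ among them, and $2m$ monomials of degree $d$, such that the determinant $\Delta$ of the monomials at the $2m$ points $q_j,y_i$ is nonzero.

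At each place, subtract from the row of $y_i$ a multiple of the row of the nearest $q_j$. This gives
\[
\sum_i\max_j\lambda(y_i,q_j)\leq-\log|\Delta|+d\sum_i(\log|y_i|+\log|q_i|).
\]
Integration gives $\epsilon m^2\ll m^{3/2}$, which is false for large $m$.

Delete the bad vertices. For each other $q$, take a list leaving fewer than $N^{1-\rho}$ new vertices $q'$, and put $g=\max_i\lambda(q,q_i)$. Delete the common neighbours of all these pairs $q,q'$, of which there are at most $N^{2-\rho+o(1)}$. By \eqref{eq:ST}, we have deleted $o(|E|)$ edges.
\end{proof}

Let $C$ be a smooth projective curve over $K_H$. By Riemann--Roch over its function field, there is a nonconstant function $\omega(y,q)$ of $q$ whose only pole is at the generic point $y$. Let $e$ be the order of that pole. On $C\times C$, the poles of $\omega$ are the diagonal and finitely many curves $y=\mathrm{const}$. For general $y$, the difference
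\[
\log^+|\omega(y,q)|-e\lambda(y,q)
\]
is bounded by an integrable function independent of $q$. So $y$ is tame for $q$ exactly when $\log^+|\omega(y,q)|$ is tame.

\begin{lem}\label{lem:siegel}
For $i=1,2,3$, let $\pi_i$ be a diffuse distribution on a smooth projective curve $C_i$. Let $S$ be an irreducible surface with dominant maps $y_i\colon S\to C_i$, such that $(y_1,y_2)$ is generically finite. Suppose that $S$ has a diffuse random point $z$ such that almost surely each $y_i(z)$ is tame for $\pi_i$. Then, for almost every $(a,b)\sim\pi_1\times\pi_2$ and every $w\in S$ above $(a,b)$, the point $y_3(w)$ is tame for $\pi_3$.
\end{lem}

\begin{proof}
Let $\omega_i$ be the kernel on $C_i$, with pole order $e_i$. Take $m$ independent samples from each $\pi_i$, and denote them by $a$, $b$ and $c$ respectively. Let $T$ be the set of triples $(a,b,c)$ for which some $w$ above $(a,b)$ satisfies
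\begin{equation}\label{eq:bad}
\Bigl\|\bigl(\log^+|\omega_3(y_3(w),c)|-\max_{c'\neq c}\log^+|\omega_3(y_3(w),c')|\bigr)^+\Bigr\|\geq\epsilon.
\end{equation}
If the conclusion fails, then by \eqref{eq:tame} there is $\epsilon>0$ such that, for all $m$, we have $|T|\geq\epsilon m^3$ with probability at least $\epsilon$.

Consider the functions $\phi_{abc}=\omega_1(y_1,a)\,\omega_2(y_2,b)\,\omega_3(y_3,c)$ on $S$. Their poles are bounded by one divisor of degree $O(m)$, so they span a space of dimension $O(m^2)$. Fix $\eta>0$ and take $m$ large. By \eqref{eq:tame} and Markov's inequality, we can choose the samples so that $|T|\geq\epsilon m^3$, and so that with probability at least $1/2$ the vector $(\phi_{abc}(z))_T$ has height at most $\eta mH$. These $z$ are Zariski dense. The linear relations
\begin{equation}\label{eq:relation}
\sum_{(a,b,c)\in T}t_{abc}\,\phi_{abc}=0
\end{equation}
are therefore cut out by $O(m^2)$ equations of height at most $\eta mH$.

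The absolute Siegel lemma \cite{RT96} states that a nonzero subspace $V\subset\Qbar^M$ contains a nonzero vector of height at most $h(V)/\dim V+O_M(1)$. Thus \eqref{eq:relation} has a nonzero solution $t$ of height $O(\eta H/\epsilon)$, with an implied constant independent of $m$. Scale it so that some $t_{abc}=1$, and take $w$ as in \eqref{eq:bad}. The map $(y_1,y_2)$ is \'etale at $w$. The coefficient of the pole of order $(e_1,e_2)$ in \eqref{eq:relation} at $w$ gives
\[
\sum_{c'}t_{abc'}\,\omega_3(y_3(w),c')=0.
\]
Hence the left side of \eqref{eq:bad} is $O(\eta/\epsilon)$. For small $\eta$ this is a contradiction.
\end{proof}

We recall the N\'eron functions $\ell_\Delta$ of divisors $\Delta$ algebraically equivalent to zero on a smooth projective variety \cite[Chapter 11]{Lan83}. The function $-\ell_\Delta$ is a Weil function of $\Delta$. Up to adding a function of the place, $\ell_\Delta$ is unique and compatible with pullback, and $\ell_{\Div\tau}=\log|\tau|$. On a curve, for divisors with disjoint supports, one has the reciprocity law
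\begin{equation}\label{eq:reciprocity}
\ell_\Delta(\Div\tau)=\log|\tau(\Delta)|.
\end{equation}
Tate's limit construction on the Albanese variety gives $|\ell_\Delta-2^{-j}\psi_j|\leq2^{-j}g_0$ for all $j$. Here $g_0$ is integrable, and each $\psi_j$ has the form $\log\max_i|u_i|-\log\max_i|v_i|$ with finitely many rational functions $u_i,v_i$.

\begin{lem}\label{lem:equi}
Let $R,R'$ be independent diffuse random points of a smooth projective curve. Suppose that almost every value of $R$ is tame for $R'$. Let $\Delta$ be a divisor of degree zero whose points are tame for both $R$ and $R'$. Then $\E\,\ell_\Delta(R)=\E\,\ell_\Delta(R')$ as functions on places.
\end{lem}

Here and below, such averages omit the finitely many points at which the function is undefined.

\begin{proof}
For integrable $g\geq0$, let $[\psi]_g$ be the truncation of $\psi$ to $[-g,g]$. By tameness, it suffices to prove
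\begin{equation}\label{eq:truncated}
\E[\psi(R)]_g=\E[\psi(R')]_g
\end{equation}
for $\psi=\ell_\Delta$ and all $g$, and hence for $\psi=\log\max|u_i|-\log\max|v_i|$. At each point and place, this $\psi$ agrees with $\log|\sum\zeta^iu_i/\sum\zeta^iv_i|$ for all but $O(1)$ of the integers $1\leq\zeta\leq J$, up to $O_J(1)$ at the places above infinity and the primes up to $J$. Averaging over $\zeta$ and letting $J\to\infty$, we reduce to $\psi=\log|\tau|$ for one nonconstant rational function $\tau$.

The function $(\tau(y)-\tau(q))^e\omega(y,q)$ has no pole on the diagonal, so it is a finite sum $\sum_{i\leq r}\alpha_i(y)\beta_i(q)$. Take samples $R_1,\dots,R_m$ and $R_1',\dots,R_m'$. The matrix $M=(\omega(R_a,R_b'))$ is almost surely invertible, because the functions $\omega(\cdot,R_b')$ have distinct poles.

Fix a place. Let $\Phi(\sigma)$ be the fraction of rows with $\psi(R_a)\leq\sigma$, and $\Phi'(\sigma)$ the fraction of columns with $\psi(R_b')<\sigma$. Let $\delta>0$, with $\delta\geq1$ at archimedean places, and suppose that $j=m(\Phi(\sigma)-\Phi'(\sigma+\delta))$ is positive. By Laplace expansion, $\det M$ is a sum of products of $m-j$ entries from different rows and one $j\times j$ minor in which $\psi(R_a)\leq\sigma$ and $\psi(R_b')\geq\sigma+\delta$. In such a minor,
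\[
\omega(y,q)=\pm\sum_{l\geq0}\sum_{i\leq r}\binom{l+e-1}{l}\alpha_i(y)\tau(y)^l\cdot\beta_i(q)\tau(q)^{-l-e}.
\]
Each $l$ occurs only $r$ times, so the Cauchy--Binet formula gains a factor $\exp(-\delta j(j-r)/2r)$. Thus
\[
\frac{\delta j(j-r)}{2r}\leq W:=\sum_a\max_b\log^+|\omega(R_a,R_b')|+G-\log|\det M|,
\]
where $G=\sum_a\log^+\max_i|\alpha_i(R_a)|+\sum_b\log^+\max_i|(\beta_i\tau^{-e})(R_b')|$. We have $W\geq0$ and $\|G\|=O(m)$. By the product formula and \eqref{eq:tame}, $\E\|W\|/m^2\to0$.

It follows that $\Phi(\sigma)-\Phi'(\sigma+\delta)\leq r/m+\sqrt{2rW/(\delta m^2)}$ for all $\sigma$. Integrate over $|\sigma|\leq g$ with $\delta=\epsilon g$, increased by $1$ at archimedean places. This gives
\[
\frac1m\sum_b[\psi(R_b')]_g-\frac1m\sum_a[\psi(R_a)]_g\leq\epsilon g+\frac{2rg}{m}+\sqrt{\frac{8rgW}{\epsilon m^2}}.
\]
Each sample mean is within $\|g\|/\sqrt m$ of the true mean in expected norm. Apply Cauchy--Schwarz to the last term, and let $m\to\infty$ and then $\epsilon\to0$. We obtain one inequality in \eqref{eq:truncated}. The other follows on replacing $\tau$ by $1/\tau$.
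\end{proof}

\section{Charts of small height}\label{sec:charts}

In this section, we construct coordinates in which a large part of one pencil has height $o(H)$.

For independent generic $x,u\in X$, let $[x,u]=\sum_{q\in Z_x\cap Z_u}\gamma_q$ be the sum of the curves joining them. Its class defines a rational map from $X\times X$ to a translate of an abelian variety. Such a map is the sum of a function of $x$ and a function of $u$. Hence there is a rational function $\tau$ with
\begin{equation}\label{eq:tau}
\Div\tau=[x,u]-[x',u]-[x,u']+[x',u'].
\end{equation}
Put $\Theta(x,x';u,u',w,w')=\tau(w)/\tau(w')$. This is a rational function on $X^6$. It does not depend on the model, because a general $\gamma_q$ misses the centre of any blow-up.

\begin{lem}\label{lem:birational}
For independent generic $x'\in X$ and $a_1,\dots,a_5\in X^4$, the map $x\mapsto(\Theta(x,x';a_i))_{i\leq5}$ is birational onto its image.
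\end{lem}

\begin{proof}
Otherwise two distinct points $x_1,x_2$, each generic over $k(x',a_1,\dots,a_5)$, have the same image. For generic $u,u'$, the divisor $[x_1,u]-[x_2,u]-[x_1,u']+[x_2,u']$ is nonzero by Lemma~\ref{lem:model}(a). So $\Theta(x_1,x';a)=\Theta(x_2,x';a)$ is a nontrivial condition on $a$. The tuple $(x',a_1,\dots,a_5)$ then has transcendence degree at most $6+5\cdot7<42$, a contradiction.
\end{proof}

Fix a bound for the degrees of these maps on the original surface $X$. A \emph{chart} is a rational map $\theta\colon X\dashrightarrow\mathbb P^5$ over $\K$ which obeys this bound and is birational onto its image $X_\theta$. The Chow points of the general curves $\theta(\gamma_q)$ sweep out a surface $Y_\theta$ of bounded degree, birational to $Y$.

The \emph{height of the chart} is the larger of the heights of the Chow points of $X_\theta$ and $Y_\theta$. The \emph{height of a vertex $q$ in the chart} is that of the Chow point of $\theta(\gamma_q)$. We declare it to be $+\infty$ for the $O(1)$ vertices such that $\theta$ is not an isomorphism at the generic point of $\gamma_q$. These notions are internal. A chart of height $O(H)$ gives a model over $K_H$, by resolving $X_\theta$ and $Y_\theta$.

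\begin{prop}\label{prop:chart}
For every $\epsilon_1>0$ there is $\epsilon_0>0$, depending only on $F$ and $\epsilon_1$, with the following property. Let $H$ be infinite. Let $G$ be a graph of type $(N,D,D^{\epsilon_0})$ with spread short side $Q$ and $D=N^{o(1)}$, rational in a model over $K_H$. Then there are a vertex $p\in P$ and a chart of height $o(H)$ in which an internal set of at least $D^{1-\epsilon_1}$ neighbours of $p$ have height $o(H)$.
\end{prop}

\begin{proof}
\emph{Step 1: the pencils.} Let $s$ be large in terms of $F$, and put $L=2D^{\epsilon_0}$. Apply Lemma~\ref{lem:gcd}, then Lemma~\ref{lem:partition} with $D'=L^{30}$, and then Lemma~\ref{lem:spread}. We obtain a subgraph of type $(N',L^{30},2L^9)$ with $N'=DL^{60}$, whose short side $P'\subset P$ is spread. By \eqref{eq:ST}, we may also delete all $q$ of degree above $L^{50}$.

A fraction $L^{-O(1)}$ of the pairs in $P'$ have a common neighbour. By convexity, for a fraction $L^{-O(s)}$ of the tuples $(p_1,\dots,p_s)\in P'^s$, there is a set $I\subset P'$ of at least $N'L^{-O(s)}$ points which share a neighbour with every $p_j$. Take $\epsilon_0$ so small that $L^{O(s)}\leq D^{\kappa/2}$. Since $P'$ is spread, we can choose the tuple to be generic, and a uniform point $x\in I$ is diffuse.

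For $x\in I$, let $q_j(x)$ be a common neighbour of $x$ and $p_j$, and let $\pi_j$ be its law. This is a diffuse distribution on $Z_{p_j}$, with atoms of mass at most $L^{O(s)}/D$. By Lemma~\ref{lem:gcd},
\begin{equation}\label{eq:selftame}
\text{every $q_j(x)$ is tame for $\pi_j$.}
\end{equation}

For distributions $\pi,\pi'$ on these pencils, let $\pi\wedge\pi'$ be the law of a uniformly chosen moving point of $\gamma_a\cap\gamma_b$, where $a\sim\pi$ and $b\sim\pi'$ are independent. It is diffuse if $\pi$ and $\pi'$ are. If $x\sim\pi_i\wedge\pi_l$ with $i\neq l$, the law of a uniform point of $Z_x\cap Z_{p_j}$ is called a \emph{derived} distribution. The $\pi_j$ and the derived distributions are called \emph{admissible}.

A general point $x$ \emph{avoids} a distribution $\pi$ on $Z_{p_j}$ if $\lambda_Z(x,q)$ is tame for $q\sim\pi$. Equivalently, every point of $Z_x\cap Z_{p_j}$ is tame for $\pi$.

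\smallskip
\emph{Step 2: for admissible $\pi,\pi',\pi''$, almost every $x\sim\pi\wedge\pi'$ avoids $\pi''$.} We apply Lemma~\ref{lem:siegel} to the normalizations of three pencils. The surface $S$ is a component of the variety of tuples $(x,y_1,y_2,y_3)$ with $x\in\gamma_{y_1}\cap\gamma_{y_2}\cap\gamma_{y_3}$. This gives two rules.
\begin{enumerate}
\item[(i)] Let $i,l,j$ be distinct, and let $\pi''$ be a diffuse distribution on $Z_{p_j}$ for which almost every $q\sim\pi_j$ is tame. Then $\pi_i\wedge\pi_l$ almost surely avoids $\pi''$. Indeed, by Lemma~\ref{lem:model}(b), only one component $S$ dominates $X$. Take $z=(x,q_i(x),q_l(x),q_j(x))$ with $x\in I$, and use \eqref{eq:selftame}.
\item[(ii)] If some diffuse random point of $X$ almost surely avoids $\pi,\pi',\pi''$, then $\pi\wedge\pi'$ almost surely avoids $\pi''$. Indeed, by Lemma~\ref{lem:model}(c), the tuples in question lie on components $S$ which dominate $X$. Take for $z$ a lift of the random point to $S$.
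\end{enumerate}
Rule (i), with two unused indices $i,l$, supplies the random point for rule (ii). This proves the claim for the $\pi_j$.

To prove it in general, it remains to check the hypothesis of (i) for a derived $\pi''$ on $Z_{p_j}$. By the case just proved, almost every $y\sim\pi''$ is tame for $\pi_j$. For samples $q_0,\dots,q_m$ from $\pi_j$, the ultrametric inequality gives
\[
\bigl(\lambda(y,q_0)-\max_{i\geq1}\lambda(q_0,q_i)\bigr)^+\leq\bigl(\lambda(y,q_0)-\max_{i\geq1}\lambda(y,q_i)\bigr)^+.
\]
The expected norm of the right side tends to zero, and the maximum on the left does not involve $y$. So almost every $q_0$ is tame for $\pi''$.

\smallskip
\emph{Step 3: reciprocity.} Let $x\sim\pi_i\wedge\pi_l$ with $i\neq l$, and let $x'\sim\pi_1\wedge\pi_2$ be independent of $x$. Let $\tau$ be given by \eqref{eq:tau} with $(u,u')=(p_3,p_4)$. We show that almost surely
\begin{equation}\label{eq:constant}
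\log|\tau(p_1)|=\log|\tau(p_2)|.
\end{equation}

If $R\in\gamma_a$, then $\lambda(z,R)\leq\lambda_Z(z,a)$ for every point $z$, up to a fixed integrable function. So a point $z$ of a curve $\gamma$ which avoids $\pi$ is tame for a random moving point of $\gamma\cap\gamma_a$, where $a\sim\pi$. By Step~2, Lemma~\ref{lem:equi} therefore applies on almost every curve $\gamma$ drawn from an admissible distribution. We may take $R,R'$ to be its moving intersections with $\pi_1,\pi_2$, and $\Delta$ to be supported on its moving intersections with other admissible samples. The components of $\Div\tau$ are such samples, from derived distributions on $Z_{p_3}$ and $Z_{p_4}$.

For $b\in Y$ put
\[
\delta(b)=\E_{a\sim\pi_1}\log|\tau(\gamma_b\cdot\gamma_a)|-\E_{a\sim\pi_2}\log|\tau(\gamma_b\cdot\gamma_a)|,
\]
where $\gamma_b\cdot\gamma_a$ now denotes the intersection cycle. Let $b$ be a sample from $\pi_1$ or $\pi_2$, let $b'\sim\pi_5$, and put $\Delta=\gamma_b-\gamma_{b'}$. Reciprocity \eqref{eq:reciprocity} on the normalization of $\gamma_a$ gives
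\[
\log|\tau(\Delta\cdot\gamma_a)|=\ell_\Delta(\Div\tau\cdot\gamma_a).
\]
By Lemma~\ref{lem:equi} on each component of $\Div\tau$, the right side has the same mean for $a\sim\pi_1$ and for $a\sim\pi_2$. Thus $\delta(b)=\delta(b')$. By Lemma~\ref{lem:equi} on $\gamma_{b'}$, we have $\delta(b')=0$.

Now let $b\sim\pi_1$. By Lemma~\ref{lem:equi} on $\gamma_b$, the mean $\mu(b)$ of $\log|\tau|$ over moving intersections is the same for $\pi_1$ and $\pi_2$. A curve from $\pi_1$ meets $\gamma_b$ in $p_1$ and $\nu-1$ moving points, while a curve from $\pi_2$ meets it in $\nu$ moving points. Hence
\[
0=\delta(b)=\log|\tau(p_1)|-\mu(b).
\]
Averaging over $b$, we find that $\log|\tau(p_1)|$ is the mean of $\log|\tau|$ over $\pi_1\wedge\pi_2$. The same holds for $p_2$, and \eqref{eq:constant} follows.

\smallskip
\emph{Step 4: the chart.} Let $K_0$ be the algebraically closed field of elements of height $o(H)$. By \eqref{eq:constant}, almost surely $\Theta(x,x';p_3,p_4,p_1,p_2)\in K_0$. The same holds for any four distinct indices. Fix a typical $x'$, and let $\theta$ be the chart of Lemma~\ref{lem:birational} formed from $x',p_1,\dots,p_{20}$.

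Almost every point of each $\pi_i\wedge\pi_l$ with $i\neq l$ is sent to a $K_0$-point. So $X_\theta$ is defined over $K_0$, and so is $\theta(\gamma_a)$ for almost every $a\sim\pi_i$. The images of the pencils $Z_{p_i}$ with $i>20$ are thus $s-20$ distinct curves on $Y_\theta$ defined over $K_0$. If $Y_\theta$ were not defined over $K_0$, it would share all these curves with a different conjugate of itself. For large $s$ this contradicts B\'ezout's theorem. Hence $\theta$ has height $o(H)$.

By overspill, an internal set of $\pi_1$-measure at least $1/2$ consists of vertices of height $o(H)$ in $\theta$. It has at least $DL^{-O(s)}\geq D^{1-\epsilon_1}$ elements if $\epsilon_0$ is small. Take $p=p_1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof-main}

In this section, we glue the charts of Proposition~\ref{prop:chart}. We return to the original $X,Y,Z$ and $k$.

We use two classical facts about a holomorphic equation $y''=\Phi(x,y,y')$; see \cite{DK16,Kru09}. It is locally equivalent to $y''=0$ near a general point if its algebra of point symmetries has dimension greater than $3$ (Lie--Tresse). The same holds if this algebra has a two-dimensional subalgebra of pointwise proportional vector fields (Lie).

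Let $\g$ be the Lie algebra of rational vector fields on $Z$ over $\K$ which project to both $X$ and $Y$. Its elements are symmetries of the equation satisfied by the pencils. Since $F$ is not flat, $\dim\g\leq3$. Being stable under automorphisms of $\K/k$, the algebra $\g$ is defined over $k$. For generic $q$, let $\g_q$ consist of the fields vanishing at $q$. By nondegeneracy, these are exactly the fields tangent to $\gamma_q$.

\begin{lem}\label{lem:lie}
Either $\g_q=0$ for generic $q$, or $\dim\g=3$ and $\g$ is the direct sum of the three lines $\g_{q_1},\g_{q_2},\g_{q_3}$ for independent generic $q_1,q_2,q_3$.
\end{lem}

\begin{proof}
By Lie's criterion, a subalgebra of dimension at least $2$ spans the tangent plane at a generic point. So $\g_q\neq0$ forces $\dim\g=3$ and $\dim\g_q=1$. The span of the generic $\g_q$ is an ideal, and it contains a nonzero field vanishing at each generic point. It therefore cannot have dimension $1$ or $2$.
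\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Our graph has type $(n,n^{1/3},L)$ with $L=n^{o(1)}$. Choose $D=n^{o(1)}$ with $L=D^{o(1)}$. By Lemmas~\ref{lem:partition} and~\ref{lem:spread}, there is a regular subgraph $G_1$ of type $(N,D,D^{o(1)})$ with spread short side $Q$, where $N=n^{1/3}D^2$. Put $\epsilon_1=10^{-3}$, and let $\epsilon_0\leq\epsilon_1$ be as in Proposition~\ref{prop:chart}.

Let $H\geq1$ be the least hyperinteger for which there is a chart of height at most $H$ in which at least $N/\sqrt D$ vertices $q$ of $G_1$ have height at most $H$. Take such a chart and its model over $K_H$.

Discard the vertices on the exceptional curves of the model. They carry $O(|P|)$ edges. A vertex with two neighbours which are $K_H$-points is itself a $K_H$-point. Applying Lemma~\ref{lem:walk}(a) with $j=2$ a bounded number of times, we obtain a rational subgraph $G_2$ of type $(N,D,D^{\epsilon_0/2})$. We may take it to be regular.

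\smallskip
\emph{Case 1: $H$ is finite.} In the model, choose a bihomogeneous form $\Phi$ over $K_H$ which vanishes on $Z$ but not on $X\times Y$. Discard the $q$ with $\Phi(\cdot,q)=0$, which lie on a curve, and restore regularity. At each archimedean place, let $u(p)$ be the orthogonal projection onto the vector of monomials of $p$, and $w(q)$ the projection onto the conjugate of the coefficient vector of $\Phi(\cdot,q)$. These define unit vectors in the Hilbert space of matrix-valued functions on the archimedean places. On edges, $\langle u(p),w(q)\rangle=0$. All heights are bounded, so the product formula and Jensen's inequality give a standard $c_0>0$ with
\[
\langle u(p),w(q)\rangle\geq c_0\qquad\text{whenever }\Phi(p,q)\neq0.
\]

Let $g(q)$ be the mean of $u(p)$ over the neighbours of $q$. Write $g=Au$, where $A$ is the averaging operator between the $L^2$ spaces of the degree measures, and put $T=AA^*$. The function $v=(T+\epsilon)^{-1}g$ has $L^2$ norm at most $\epsilon^{-1/2}$, and $g-Tv=\epsilon v$. For the walks of Lemma~\ref{lem:walk}(b), this gives
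\[
\E\Bigl|g(q)-\frac1m\sum_iv(q_i)\Bigr|^2\leq\epsilon+\frac1{\epsilon m}.
\]
Take $\epsilon$ small and then $m$ large. By Lemma~\ref{lem:walk}(b), there are infinitely many $q$ whose vectors $g(q)$ lie within $c_0/4$ of each other. Fix one of them, $q'$, and choose another, $q$, such that $\Phi(\cdot,q')$ does not vanish on $\gamma_q$. Then $\langle g(q),w(q')\rangle\geq c_0/2$, whereas $\langle g(q'),w(q')\rangle=0$. This is a contradiction.

\smallskip
\emph{Case 2: $H$ is infinite.} Call $p$ \emph{$\eta$-good} if there is a chart $\theta_p$ of height at most $\eta H$ in which at least $D^{1-\epsilon_1}$ neighbours of $p$ have height at most $\eta H$. For standard $\eta>0$, Proposition~\ref{prop:chart} shows that the other points carry less than half of the edges of $G_2$. By overspill, this holds for some infinitesimal $\eta$. By \eqref{eq:ST}, there are at least $D^{-\epsilon_0}N^2/D^3$ good points. Keep the edges from each good $p$ to those neighbours, and pass to a regular subgraph $G_3$, of type $(N,D,2D^{2\epsilon_1})$.

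Let $K_0$ be the field of elements of height $o(H)$, and let $\partial$ be a derivation of $\K$ which vanishes on $K_0$. A \emph{lift} of $\partial$ is an extension to a derivation of $\K(Z)$ preserving $\K(X)$ and $\K(Y)$. The lifts form an affine space over $\g$. Each chart $\theta_p$ gives a model over $K_0$, and hence a lift $\xi_p$ which acts on coefficients. Since $K_0$ is algebraically closed, the curve $\theta_p(\gamma_q)$ is defined over $K_0$ exactly when $\xi_p$ preserves the ideal of $\gamma_q$ for every $\partial$.

Let $\Lambda(q)$ be the set of lifts of $\partial$ preserving the ideal of $\gamma_q$. For a vertex $q$ of $G_3$, it is an affine subspace parallel to $\g_q$, and it contains $\xi_p$ for every neighbour $p$.

We claim that, for a random $q$ and two independent random neighbours $p,p'$ in $G_3$,
\begin{equation}\label{eq:glue}
\text{almost surely, }\xi_p=\xi_{p'}\text{ for every }\partial.
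\end{equation}
This is immediate if $\g_q=0$. Otherwise the $\Lambda(q)$ are lines in affine $3$-space, and by Lemma~\ref{lem:lie} three generic ones have independent directions. Take four walks $q,p_i,q_i$, and a second random neighbour $q_1'$ of $p_1$. By Lemma~\ref{lem:walk}(b), almost surely the tuples $(q,q_1,q_2,q_3,q_4)$ and $(q_1,q_1')$ are generic, and a Zariski dense set of vertices $\tilde q$ share a neighbour with each of $q_1,q_2,q_3,q_4$. The same holds with $q_1'$ in place of $q_1$. These events do not involve $\partial$.

Write $\Lambda_i=\Lambda(q_i)$, and suppose that $\Lambda_2,\Lambda_3,\Lambda_4$ are pairwise disjoint. They then lie in one ruling of a smooth quadric, and the lines $\Lambda(\tilde q)$ lie in the other ruling. The line $\Lambda_1$ meets three different $\Lambda(\tilde q)$, so it lies in the first ruling. So does $\Lambda(q_1')$. But these two lines are distinct and both contain $\xi_{p_1}$, which is impossible.

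Hence two of $\Lambda_2,\Lambda_3,\Lambda_4$ meet, in a point $\xi$. A line which meets two lines through $\xi$, and is not parallel to their plane, passes through $\xi$. This applies first to $\Lambda(q)$ and to the generic $\Lambda(\tilde q)$, and then to the third line. So $\xi_{p_2}=\xi_{p_3}=\xi$, which proves \eqref{eq:glue}.

Choose an internal set of triples $(q,p,p')$ of probability at least $1/2$ on which \eqref{eq:glue} holds. For each $q$, fix the most popular $p'$ and keep the edges $(p,q)$ which occur with it. This retains half of the edges. Pass to a regular subgraph, of type $(N,D,D^{3\epsilon_1})$. In it, any two points at finite distance have the same lifts.

Fix an edge $(p_0,q_0)$ of this subgraph. By regularity, at least $D^{-3/2}N$ vertices lie at distance two from $q_0$. Applying Lemma~\ref{lem:walk}(a) with $j=1$ twice, we find more than $2N/\sqrt D$ vertices $q$ at bounded distance from $q_0$. Their curves are preserved by $\xi_{p_0}$ for every $\partial$. So all but $O(1)$ of them have height $o(H)$ in the chart $\theta_{p_0}$, which itself has height $o(H)$. They form an internal set, and this contradicts the minimality of $H$.
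\end{proof}

\begin{rem}
Non-flatness is used only in Lemma~\ref{lem:spread} and in the bounds on $\g$. For lines, $\g=\mathfrak{sl}_3$, and \eqref{eq:glue} need not hold: different pencils may have small height in different projective coordinates.
\end{rem}

\end{document}
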